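\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathsf C}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dy}{\,\mathrm dy}
\newcommand{\dxi}{\,\mathrm d\xi}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Regularity for the fractional Gelfand problem]{Regularity for the fractional Gelfand problem with convex nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

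\begin{abstract}
Interior Sobolev and H\"older estimates that do not depend on the nonlinearity are proved for stable solutions of $(-\Delta)^su=f(u)$, where $s\in(0,1)$ and $f$ is nonnegative, nondecreasing and convex. An $H^{1+s}$-estimate holds in every dimension $N$, and a H\"older estimate holds if
$$N\le4\quad\mbox{or}\quad N\le 2+8s.$$
In these dimensions the extremal solution of the fractional Gelfand problem is bounded, for every convex nonlinearity and every bounded smooth domain. For $s\ge\frac78$ this is the entire expected range $N\le9$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns stable solutions of the semilinear equation
\begin{equation}\label{PDE}
(-\Delta)^su=f(u)\quad\mbox{in }\Omega\subset\R^N
\end{equation}
of order $s\in(0,1)$; see Definition~\ref{def:sol}. The motivation comes from the fractional Gelfand problem
\begin{equation}\label{Gelfand}
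(-\Delta)^su=\lambda f(u)\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{in }\R^N\setminus\Omega,
\end{equation}
in a bounded smooth domain, where
\begin{equation}\label{ass:f}
f\in C^1([0,\infty))\mbox{ is convex and nondecreasing},\quad f(0)>0,\quad \lim_{t\to\infty}\frac{f(t)}t=\infty .
\end{equation}
Ros-Oton \& Serra \cite[Proposition 1.2]{RS-extremal} showed that there is $\lambda^*\in(0,\infty)$ with the following properties. For $\lambda\in(0,\lambda^*)$ problem \eqref{Gelfand} has a minimal bounded solution $u_\lambda$, which is stable, and for $\lambda>\lambda^*$ it has no bounded solution. As $\lambda\uparrow\lambda^*$, the functions $u_\lambda$ increase to a weak solution $u^*\in L^1(\Omega)$, the \emph{extremal solution}. The basic question is whether $u^*$ is bounded.

For the Laplacian this question of Brezis \cite{Brezis} was answered by Cabr\'e \& Figalli \& Ros-Oton \& Serra \cite{CFRS}: the extremal solution is bounded if $N\le9$, and the dimension is optimal. Much less is known for $s<1$. To our knowledge, for general $f$ and $\Omega$ boundedness has been proved only when $N<4s$. For $s\le\frac14$ this covers no dimension at all.

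Our {\bf main results} rest on an interior $H^{1+s}$-estimate, which holds in all dimensions with a constant independent of $f$. We derive H\"older estimates from it in two regimes. The {\bf first regime} is $N<4+2s$. It contains the dimensions $N\le4$ for every order $s$, and the H\"older exponent is explicit. The {\bf second regime} is $5\le N\le2+8s$. In both regimes we conclude that $u^*$ is bounded, without any convexity assumption on $\Omega$.

\subsection{Statement of the main results}
We begin with the extremal solution.

\begin{theorem}[Boundedness of the extremal solution]\label{thm:extremal}
Let $s\in(0,1)$ and
$$1\le N\le\max\{4,\,2+8s\}.$$
Let $\Omega\subset\R^N$ be a bounded smooth domain and let $f$ satisfy \eqref{ass:f}. Then the extremal solution of \eqref{Gelfand} belongs to $L^\infty(\Omega)$.
\end{theorem}

The other results are local. Outside $\Omega$ the solution need not have any regularity, and it enters only through
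$$
\T(u;x_o,R):=R^{2s}\int_{\R^N}\frac{|u(x)|}{(R+|x-x_o|)^{N+2s}}\dx .
$$
From now on $f$ is a $C^1$-function on a closed interval that contains the values taken by $u$ in $\Omega$.

\begin{theorem}[Universal $H^{1+s}$-regularity]\label{thm:Sobolev}
Let $N\ge1$, $s\in(0,1)$, and let $f$ be nonnegative and convex. There is $C=C(N,s)$ such that any locally bounded, stable solution of \eqref{PDE} satisfies
$$
[\nabla u]_{W^{s,2}(B_{R/2})}\le C R^{\frac N2-1-s}\,\T(u;x_o,R)
$$
on every ball $B_R\equiv B_R(x_o)\Subset\Omega$.
\end{theorem}

In low dimensions the proof of this theorem contains enough information to control the oscillation of $u$.

\begin{theorem}[H\"older regularity for $N<4+2s$]\label{thm:low}
Let $s\in(0,1)$, $1\le N<4+2s$, and let $f$ be nonnegative and convex. Let $\alpha\in(0,1)$ satisfy $\alpha\le2+s-\frac N2$. There is $C=C(N,s,\alpha)$ such that any locally bounded, stable solution of \eqref{PDE} satisfies
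\begin{equation}\label{est:Holder}
\|u\|_{L^\infty(B_{R/2})}+R^\alpha[u]_{C^{0,\alpha}(B_{R/2})}\le C\,\T(u;x_o,R)
\end{equation}
on every ball $B_R\equiv B_R(x_o)\Subset\Omega$.
\end{theorem}

In higher dimensions we also use the monotonicity of $f$.

\begin{theorem}[H\"older regularity for $5\le N\le2+8s$]\label{thm:high}
Let $s\in(0,1)$, $5\le N\le2+8s$, and let $f$ be nonnegative, nondecreasing and convex. There are $\alpha\in(0,1)$ and $C$, depending only on $N$ and $s$, such that any locally bounded, stable solution of \eqref{PDE} satisfies \eqref{est:Holder} on every ball $B_R(x_o)\Subset\Omega$.
\end{theorem}

\subsection{Summary of earlier work}
For $s=1$, exponential and power nonlinearities were treated by Crandall \& Rabinowitz \cite{CR}. For general convex $f$, boundedness of $u^*$ is due to Nedev \cite{Nedev} if $N\le3$, to Cabr\'e \cite{Cabre} and Villegas \cite{Villegas} if $N=4$, and to \cite{CFRS} if $N\le9$.

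For $s<1$, Ros-Oton \& Serra \cite{RS-extremal} obtained the range $N<4s$ for convex $f$. They reached $N<10s$ under the hypothesis that $ff''/(f')^2$ has a limit at infinity. Sanz-Perela \cite{SP} treated the ball for $2\le N<2(s+2+\sqrt{2(s+1)})$. The work closest to ours is that of Cabr\'e \& Sanz-Perela \cite{CSP}. For the single order $s=\frac12$ and $N\le4$ they proved an estimate of the form \eqref{est:Holder}, which gives boundedness of $u^*$ in convex domains. Theorem~\ref{thm:low} extends their estimate to all orders. For $s=\frac12$, Theorem~\ref{thm:extremal} reaches $N=6$ and allows nonconvex domains.

The expected threshold comes from the function $-2s\log|x|$, which solves \eqref{PDE} with an exponential nonlinearity. Ros-Oton \cite{RO} showed that it is unstable precisely when
\begin{equation}\label{threshold}
\frac{\Gamma(\frac N2)\Gamma(1+s)}{\Gamma(\frac{N-2s}2)}>\frac{\Gamma^2(\frac{N+2s}4)}{\Gamma^2(\frac{N-2s}4)}.
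\end{equation}
Under this condition he proved that $u^*$ is bounded for $f(u)=e^u$ in a class of symmetric domains. Condition \eqref{threshold} holds for $2s<N\le7$ and fails for $N\ge10$. Theorem~\ref{thm:extremal} therefore gives the entire expected range if $s\ge\frac78$. It does not do so for smaller $s$: the cases $5\le N\le9$ with $s<\frac{N-2}8$ are not decided here. In particular, the results of \cite{RO,SP} for symmetric domains are not contained in ours.

\subsection{Techniques}
The starting point is the \emph{tail estimate for finite differences} of B\"ogelein \& Duzaar \& Liao \& Molica Bisci \& Servadei \cite[Lemma 3.1]{BDLMS}. In the long-range part of the differenced equation, they shift the increment from the solution to the kernel. This gains a power of the step size although the solution is rough outside the domain. With a smooth cut-off, as in \cite{GJS}, the shift can be made twice, which lets us work with second differences of local solutions. We also follow \cite{BDLMS} in proving higher Sobolev regularity first and deducing H\"older regularity afterwards.

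Since $f$ is convex, the negative second differences of $u$ are subsolutions of the linearized equation. Stability then bounds the interaction between their positive and negative parts. For first derivatives, bounds of this kind go back to Cinti \& Serra \& Valdinoci \cite{CSV}; see also \cite{FS,CCS}. For second differences the resulting bound involves the $H^{1+s}$-norm of $u$. We control this norm by applying the Cauchy--Schwarz inequality for the second variation to a first derivative and a second difference. The interaction bound then says that $u$ is nearly convex or nearly concave in each direction on each small ball. The error is subcritical if $N<4+2s$.

In the second regime we test with the weighted radial derivative, as in \cite{CFRS}. A direct transcription of that computation leads to the condition $N<10s$. Instead, we use stability in its dual (Birman--Schwinger) form: multiplication by $f'(u)\ge0$ is a contraction from $\dot H^s$ to $\dot H^{-s}$. The Mellin transform reduces the estimate to an inequality for the Gamma function.

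Finally, Theorem~\ref{thm:extremal} follows from the interior estimates by a blow-up argument in the manner of Gidas \& Spruck \cite{GS}. The blow-up is taken at heights adapted to $f$, so that no boundary version of \eqref{est:Holder} is needed.

\section{Preliminaries}

\subsection{Notation and definitions}
We write $L:=(-\Delta)^s$ for the operator with symbol $|\xi|^{2s}$ and kernel $K(z)=c_{N,s}|z|^{-N-2s}$. Its bilinear form is
$$
\E(\varphi,\psi):=\frac12\iint\big(\varphi(x)-\varphi(y)\big)\big(\psi(x)-\psi(y)\big)K(x-y)\dx\dy,
$$
and $\E(\varphi):=\E(\varphi,\varphi)$. Expanding the products gives
\begin{equation}\label{localization}
\E(\eta g)-\E(g,\eta^2g)=\frac12\iint g(x)g(y)\big(\eta(x)-\eta(y)\big)^2K(x-y)\dx\dy .
\end{equation}
Norms without a domain are taken over $\R^N$. The space $H^\sigma(B_R)$ consists of restrictions of functions in $H^\sigma(\R^N)$ and carries the quotient norm. We set $w^\pm:=\max\{\pm w,0\}$, and $L^1_{2s}$ denotes the space of functions with $\T(u;0,1)<\infty$.

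Unless stated otherwise, the positive constants $c,C,\kappa$ depend only on $N$ and $s$. When radii $r<R$ are given, $\CC$ stands for any constant of the form $C(R-r)^{-\kappa}$. We fix $m:=N+5$ and cut-off functions
$$
\zeta_{r,R}\in C_c^\infty(B_R,[0,1]),\qquad \zeta_{r,R}=1\mbox{ in }B_{(r+R)/2},\qquad \|\zeta_{r,R}\|_{C^m}\le\CC .
$$

\begin{definition}[Stable solution]\label{def:sol}
A function $u\in L^\infty_{\rm loc}(\Omega)\cap L^1_{2s}$ is a locally bounded, stable solution of \eqref{PDE} if it solves the equation in the sense of distributions and, with $V:=f'(u)$,
$$
Q(\varphi):=\E(\varphi)-\int_\Omega V\varphi^2\dx\ge0\qquad\mbox{for all }\varphi\in C_c^\infty(\Omega).
$$
\end{definition}

As $V$ is locally bounded, $Q\ge0$ on all $H^s$-functions with compact support in $\Omega$. The associated bilinear form $Q(\cdot,\cdot)$ therefore satisfies the Cauchy--Schwarz inequality.

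If $f$ is locally Lipschitz, repeated use of the interior Schauder estimates \cite[Propositions 2.8, 2.9]{Silvestre} shows that a locally bounded solution belongs to $C^\beta_{\rm loc}(\Omega)$ for all $\beta<1+2s$. Hence $u\in C^1(\Omega)\cap H^{1+s}_{\rm loc}(\Omega)$, and the equation holds pointwise. These bounds depend on $f$, and before \S\,\ref{sec:extremal} they are used only qualitatively.

We shall also use the following iteration lemma \cite[Lemma 6.1]{Giusti}.

\begin{lemma}\label{lem:iter}
Let $Z\ge0$ be bounded on $[r_o,R_o]$, and suppose that $Z(r)\le\frac12Z(R)+A(R-r)^{-\kappa}$ whenever $r_o\le r<R\le R_o$. Then $Z(r_o)\le C(\kappa)A(R_o-r_o)^{-\kappa}$.
\end{lemma}

\subsection{Fractional Sobolev spaces}
The first lemma collects two standard commutator estimates.

\begin{lemma}\label{lem:comm}
For $\eta\in C_c^\infty(B_3)$ and $g,\psi\in H^s$ we have
\begin{align}
|\E(\eta g,\psi)-\E(g,\eta\psi)|&\le C\|\eta\|_{C^m}\|g\|_{H^s}\|\psi\|_{H^{s-1}},\label{comm1}\\
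|\E(\eta g)-\E(g,\eta^2g)|&\le C\|\eta\|_{C^m}^2\|g\|^2_{H^{s-1}}.\label{comm2}
\end{align}
\end{lemma}

\begin{proof}
The left-hand sides equal $|\langle[L,\eta]g,\psi\rangle|$ and $\frac12|\langle[[L,\eta],\eta]g,g\rangle|$. Write $|\xi|^{2s}=a(\xi)+a_o(\xi)$, with $a$ smooth and $a_o$ bounded and compactly supported. The multiplier $a_o$ maps $H^{s-1}$ to $H^{1-s}$, so its contribution obeys both bounds. With $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, Peetre's inequality gives
\begin{gather*}
|a(\xi+k)-a(\xi)|\le C\langle k\rangle^3\langle\xi\rangle^{s}\langle\xi+k\rangle^{s-1},\\
|a(\xi+k+k')-a(\xi+k)-a(\xi+k')+a(\xi)|\le C\langle k\rangle^4\langle k'\rangle^4\langle\xi\rangle^{s-1}\langle\xi+k+k'\rangle^{s-1}.
\end{gather*}
In Fourier variables the two commutators are given by these differences, integrated against $\hat\eta(k)$ and $\hat\eta(k)\hat\eta(k')$ respectively. Since $\int\langle k\rangle^4|\hat\eta|\,\mathrm dk\le C\|\eta\|_{C^m}$, the Cauchy--Schwarz inequality in $\xi$ completes the proof.
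\end{proof}

Taking positive parts is not a bounded operation on $H^{s-1}$. The next lemma shows that the defect is controlled by an arbitrarily small multiple of the interaction between the two signs.

\begin{lemma}\label{lem:sign}
For any compactly supported Lipschitz function $W$ and any $\mu\ge1$,
$$
\|W^+\|^2_{H^{s-1}}\le C\mu^{-2s}\iint W^+(x)W^-(y)K(x-y)\dx\dy+\mu^{2-2s}\|W\|^2_{H^{s-1}}.
$$
\end{lemma}

\begin{proof}
Let $J_\mu$ be the kernel of $(\mu^2-\Delta)^{s-1}$. The Bessel kernel $J_1$ satisfies $0<J_1\le CK$; see \cite[Chapter V.3]{Stein}. Hence $J_\mu(z)=\mu^{N+2s-2}J_1(\mu z)\le C\mu^{-2}K(z)$. The norm defined by $\|g\|_\mu^2:=\langle J_\mu*g,g\rangle$ satisfies
$$
\mu^{2s-2}\|g\|^2_{H^{s-1}}\le\|g\|_\mu^2\le\|g\|^2_{H^{s-1}}.
$$
The claim follows from $\|W^+\|_\mu^2+\|W^-\|_\mu^2=\|W\|_\mu^2+2\langle J_\mu*W^+,W^-\rangle$.
\end{proof}

\subsection{An inequality for the Gamma function}
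This subsection is needed only in \S\,\ref{sec:high}. It is the source of the condition $N\le2+8s$. We set
$$
P(w):=\frac{\Gamma(w+s)}{\Gamma(w)},\qquad
\Pi(a,b,y):=\frac{|P(a+iy)|^4}{|P(a-b+iy)|^2\,|P(a+b+iy)|^2}.
$$

\begin{lemma}\label{lem:Gamma}
Let $s\in[\frac38,1)$. There is $\vartheta=\vartheta(s)\in(0,1)$ such that
$$
\Pi(a,b,y)\le1+\vartheta\,\frac{s^2}{y^2}\qquad\mbox{whenever }0<b\le\tfrac{1+3s}2,\ a\ge b,\ y\ne0.
$$
\end{lemma}

\begin{proof}
{\bf Step 1: An integral representation.} Put $S:=b^2+4y^2$, $\nu:=b^2/S$ and $\tau(t):=1-S/(t^2+y^2)$. A direct computation gives
$$
p(t):=\log\Big|1-\frac{b^2}{(t+iy)^2}\Big|^2=\log\big(1-\nu+\nu\tau(t)^2\big).
$$
Euler's product yields $\Gamma(w)^2/(\Gamma(w-b)\Gamma(w+b))=\prod_{j\ge0}(1-b^2/(w+j)^2)$. Therefore
$$
\log\Pi=\int_Ep'\,\mathrm dt,\qquad E:=\bigcup_{j\ge0}[a+j,a+j+s].
$$
On $[0,\infty)$ the function $\tau$ increases from a negative value to $1$, and
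\begin{equation}\label{tau'}
\tau'=\tfrac2S(1-\tau)^{\frac32}(S-y^2+y^2\tau)^{\frac12}.
\end{equation}
Thus $q:=(p')^+$ is positive exactly where $\tau>0$, and $\int_0^\infty q\,\mathrm dt=-\log(1-\nu)$. On that set $q=2\nu\tau\tau'/(1-\nu+\nu\tau^2)$. Regarding $q$ as a function of $\tau\in(0,1)$, we find
$$
\tau\frac{\mathrm d}{\mathrm d\tau}\log q=1-\frac{2\nu\tau^2}{1-\nu+\nu\tau^2}-\frac{3\tau}{2(1-\tau)}+\frac{y^2\tau}{2(S-y^2+y^2\tau)}.
$$
The last three summands have derivatives at most $0$, $-\frac32$ and $\frac16$. So the right-hand side decreases strictly from $1$ to $-\infty$. It follows that $q$ first increases strictly and then decreases strictly to $0$. In particular, its superlevel sets are intervals, and one of them, say $J$, has length $s$.

{\bf Step 2: Estimate of the integral.} Every interval $I$ satisfies
$$|E\cap I|\le s|I|+(1-s)\min\{|I|,s\}.$$
Applying this to the superlevel sets of $q$ and integrating over the levels, we get
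$$
\log\Pi\le-s\log(1-\nu)+(1-s)\int_Jq\,\mathrm dt.
$$
The maximum of $\tau(1-\tau)^{3/2}$ on $[0,1]$ is $\frac25(\frac35)^{3/2}<\frac3{16}$. By \eqref{tau'} we therefore have $(\tau^2)'\le\frac34S^{-1/2}$ on $J$, and consequently
\begin{equation}\label{Pi}
\Pi\le\Big(1+\frac{b^2}{4y^2}\Big)^s\Big(1+\frac{b^2}{4y^2}\cdot\frac{3s}{4\sqrt{b^2+4y^2}}\Big)^{1-s}.
\end{equation}

{\bf Step 3: Conclusion.} The right-hand side of \eqref{Pi} increases with $b$, so it suffices to bound it for $b=\frac{1+3s}2$. For this value put
$$\eps:=\frac{3s}{4b}=\frac{3s}{2+6s},\qquad d:=\nu(1-\eps\sqrt\nu)\ge(1-\eps)\nu.$$
The right-hand side of \eqref{Pi} equals $(1-d)^{1-s}/(1-\nu)$. The binomial series gives $(1-d)^{1-s}\le1-(1-s)(d+\frac s2d^2)$, and
$$
d+\tfrac s2d^2\ge\nu\big[1-\eps\sqrt\nu+\tfrac s2(1-\eps)^2\nu\big]\ge\nu\Big[1-\frac{\eps^2}{2s(1-\eps)^2}\Big].
$$
Since $\nu/(1-\nu)=b^2/(4y^2)$, we arrive at
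$$
\Pi\le1+\frac s{4y^2}\Big[b^2+\frac{9(1-s)}{32(1-\eps)^2}\Big].
$$
It remains to see that the bracket is smaller than $4s$. As $4s-b^2=\frac14(1-s)(9s-1)$, this amounts to $\frac98(1-\eps)^{-2}<9s-1$. If $\frac38\le s\le\frac12$, then $\eps\le\frac3{10}$, and the inequality follows from $\frac{225}{98}<\frac{19}8$. If $s>\frac12$, then $\eps<\frac38$, and it follows from $\frac{72}{25}<\frac72$.
\end{proof}

\section{Energy inequalities}\label{sec:energy}

In this section we derive energy inequalities for second differences and prove Theorem~\ref{thm:Sobolev}. The hypotheses on $f$ are preserved when $u$ is translated or dilated, or when a constant is added to it. Hence in \S\S\,\ref{sec:energy}--\ref{sec:high} we may assume that $B_2\Subset\Omega$. Throughout, $f$ is nonnegative and convex and $u$ is a locally bounded, stable solution. We abbreviate
$$
\T:=\T(u;0,1),\qquad \mathbf X(R):=\|u\|_{H^{1+s}(B_R)}+\T,\qquad\mathbf Y(R):=\|u\|_{H^s(B_R)}+\T,
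$$
and
$$
w_h(x):=\frac{2u(x)-u(x+h)-u(x-h)}{|h|^2}.
$$

\subsection{Tail estimate for second differences}
Outside $\Omega$ there is no bound for $w_h$ that is uniform in $h$. Its contribution to the equation is bounded nonetheless. The following is a second order version of \cite[Lemma 3.1]{BDLMS} for the linear operator.

\begin{lemma}\label{lem:tail}
Let $0<r<R\le2$ and $\zeta=\zeta_{r,R}$. Then
\begin{equation}\label{eq:loc-u}
L(\zeta u)=f(u)+F\quad\mbox{in }B_r,\qquad\mbox{with }\|F\|_{C^2(B_r)}\le\CC\,\T.
\end{equation}
If $0<|h|\le2-R$, then also
\begin{equation}\label{eq:loc-w}
L(\zeta w_h)\le Vw_h+\CC\,\T\quad\mbox{in }B_r.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in B_r$ let $k_x(y):=(1-\zeta(y))K(x-y)$. On the support of $1-\zeta$ we have $|x-y|\ge c(R-r)(1+|y|)$. Hence $k_x(y)$ and its derivatives in $x$ and $y$ up to order two are bounded by $\CC(1+|y|)^{-N-2s}$. For any $g\in L^1_{2s}$ we have
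$$
L(\zeta g)=Lg+\int g(y)k_x(y)\dy\quad\mbox{in }B_r .
$$
The choice $g=u$ gives \eqref{eq:loc-u}. For $g=w_h$ we move the increments onto the kernel and obtain
$$
\bigg|\int w_hk_x\dy\bigg|=\bigg|\int u(y)\,\frac{2k_x(y)-k_x(y+h)-k_x(y-h)}{|h|^2}\dy\bigg|\le\CC\,\T.
$$
By convexity, $f(u(x))-f(u(x\pm h))\le V(x)(u(x)-u(x\pm h))$. Thus $Lw_h\le Vw_h$ in $B_r$, and \eqref{eq:loc-w} follows.
\end{proof}

\subsection{Energy inequalities for second differences}
The interaction between the two signs of $w_h$ is measured by
$$
\mathbf G_h(r):=\iint_{B_r\times B_r}w_h^+(x)w_h^-(y)K(x-y)\dx\dy .
$$
It is finite for $r+|h|\le2$, since $w_h^+(x)w_h^-(y)\le|w_h(x)-w_h(y)|^2$.

\begin{proposition}[Energy inequalities]\label{prop:energy}
Let $1\le r<R\le2$, $0<|h|\le\frac14(R-r)$ and $\eta\in C_c^\infty(B_r)$. Then
\begin{align}
\mathbf G_h(r)&\le\CC\,\mathbf X(R)^2,\label{en:G}\\
Q(\eta w_h^+)+\|\eta w_h^+\|^2_{H^{s-1}}&\le\CC\|\eta\|^2_{C^m}\mathbf X(R)^2,\label{en:second}\\
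Q(\eta\,\partial_iu)&\le\CC\|\eta\|^2_{C^m}\mathbf Y(R)^2,\qquad i=1,\dots,N.\label{en:first}
\end{align}
\end{proposition}

\begin{proof}
Let $r\le\rho<\rho'\le R':=\frac14(r+3R)$, and put $W:=\zeta_{\rho,\rho'}w_h$. We write $\CC'$ for constants of the form $C(\rho'-\rho)^{-\kappa}$. Given $\eta\in C_c^\infty(B_\rho)$, we test \eqref{eq:loc-w} with $\eta^2W^+$. Since
$$
\E(W,\eta^2W^+)=\E(W^+,\eta^2W^+)+\iint\eta^2(x)W^+(x)W^-(y)K(x-y)\dx\dy,
$$
we obtain
\begin{align}\label{en:basic}
Q(\eta W^+)&+\iint\eta^2(x)W^+(x)W^-(y)K(x-y)\dx\dy\nonumber\\
&\le\E(\eta W^+)-\E(W^+,\eta^2W^+)+\CC'\T\int\eta^2W^+\dx\nonumber\\
&\le\CC'\|\eta\|^2_{C^m}\big(\|W^+\|^2_{H^{s-1}}+\T^2\big).
\end{align}
The last line uses \eqref{comm2} and the duality between $H^{s-1}$ and $H^{1-s}$. Both terms on the left-hand side are nonnegative, the first one by stability.

The map $u\mapsto w_h$ has the symbol $|h|^{-2}(2-2\cos(h\cdot\xi))\le|\xi|^2$, and $W$ depends only on the values of $u$ in $B_R$. Hence $\|W\|_{H^{s-1}}\le\CC'\mathbf X(R)$. Lemma~\ref{lem:sign} now gives
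\begin{equation}\label{en:W+}
\|W^+\|^2_{H^{s-1}}\le C\mu^{-2s}\mathbf G_h(\rho')+\CC'\mu^{2-2s}\mathbf X(R)^2\qquad\mbox{for all }\mu\ge1.
\end{equation}

Given $r\le\rho_1<\rho_2\le R'$, we use \eqref{en:basic} and \eqref{en:W+} with $\rho=\frac12(\rho_1+\rho_2)$, $\rho'=\rho_2$ and $\eta=\zeta_{\rho_1,\rho}$. A suitable $\mu$ of the form $C(\rho_2-\rho_1)^{-\kappa}$ yields
$$
\mathbf G_h(\rho_1)\le\tfrac12\mathbf G_h(\rho_2)+C(\rho_2-\rho_1)^{-\kappa}\mathbf X(R)^2.
$$
By Lemma~\ref{lem:iter} we get $\mathbf G_h(\frac{r+R}2)\le\CC\,\mathbf X(R)^2$, which contains \eqref{en:G}. Using \eqref{en:basic} and \eqref{en:W+} once more, with $\rho=r$, $\rho'=\frac{r+R}2$ and $\mu=1$, we obtain \eqref{en:second}.

Finally, let $g:=\partial_i(\zeta_{r,R}u)\in H^s$. By \eqref{eq:loc-u} we have $Lg=Vg+\partial_iF$ in $B_r$. Testing with $\eta^2g$ gives
$$
Q(\eta g)=\E(\eta g)-\E(g,\eta^2g)+\int\eta^2g\,\partial_iF\dx .
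$$
As $\|g\|_{H^{s-1}}\le\CC\,\mathbf Y(R)$, estimate \eqref{en:first} follows from \eqref{comm2} and the bound for $F$.
\end{proof}

\subsection{\texorpdfstring{$H^{1+s}$}{H(1+s)}-regularity}
The right-hand side of \eqref{en:first} contains one derivative fewer than that of \eqref{en:second}. We exploit this by pairing the two test functions.

\begin{proof}[\textbf{\upshape Proof of Theorem~\ref{thm:Sobolev}}]
Let $1\le r<R\le2$ and $\rho:=\frac12(r+R)$. Set $\eta:=\zeta_{r,\rho}$ and $v:=\zeta_{\rho,R}u$, so that $Lv=f(u)+F$ in $B_\rho$. We write $\mathbf X,\mathbf Y$ for $\mathbf X(R),\mathbf Y(R)$. For small $h$ let $\psi:=\eta w_h^+$ and $\varphi_i:=\eta\,\partial_iv$, and consider
$$
\mathbf I:=\sum_{i=1}^N\big[Q(x_i\varphi_i,\psi)-Q(\varphi_i,x_i\psi)\big].
$$
We apply Proposition~\ref{prop:energy} with the radii $\rho<R$ and the functions $\eta$ and $x_i\eta$. Together with the Cauchy--Schwarz inequality for $Q$, this gives
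\begin{equation}\label{I-upper}
|\mathbf I|\le\CC\,\mathbf X\mathbf Y,\qquad\|\psi\|_{H^{s-1}}\le\CC\,\mathbf X.
\end{equation}

On the other hand, the potential $V$ cancels in $\mathbf I$, so that $\mathbf I=\sum_i\langle[L,x_i]\varphi_i,\psi\rangle$. The homogeneity of $L$ means that $\sum_i[L,x_i]\partial_i=2sL$. Writing $\varphi_i=\partial_i(\eta v)-v\,\partial_i\eta$, we obtain
$$
\mathbf I=2s\int\eta f(u)\psi\dx+2s\int\eta F\psi\dx+2s\langle[L,\eta]v,\psi\rangle-\sum_{i=1}^N\langle[L,x_i](v\,\partial_i\eta),\psi\rangle .
$$
In the last term $x_i$ may be cut off outside $B_2$. By \eqref{comm1} and \eqref{eq:loc-u}, the last three terms are bounded by $\CC\,\mathbf Y\|\psi\|_{H^{s-1}}$. Since $f\ge0$, we infer from \eqref{I-upper} that
$$
\int\eta^2f(u)w_h\dx\le\int\eta^2f(u)w_h^+\dx\le\CC\,\mathbf X\mathbf Y.
$$
We take $h=te_j$, move one difference onto $\eta^2f(u)\in C_c^1(B_\rho)$, and let $t\to0$. The result is
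$$
\int V\eta^2(\partial_ju)^2\dx\le\CC\,\mathbf X\mathbf Y-\big\langle Lv-F,\partial_j(\eta^2)\,\partial_jv\big\rangle\le\CC\,\mathbf X\mathbf Y,
$$
where the last step uses $\|Lv\|_{H^{-s}}\le\CC\,\mathbf Y$ and $\|\partial_jv\|_{H^s}\le\CC\,\mathbf X$. Adding \eqref{en:first} and using $\mathbf Y\le\mathbf X$, we get $\E(\eta\,\partial_ju)\le\CC\,\mathbf X\mathbf Y$ for all $j$. Therefore
$$
\mathbf X(r)^2\le2\|\eta u\|^2_{H^{1+s}}+2\T^2\le\CC\,\mathbf X(R)\mathbf Y(R).
$$
Interpolation between $H^{1+s}(B_R)$ and $L^1(B_R)$ gives $\mathbf Y(R)\le\eps\mathbf X(R)+C\eps^{-\kappa}\T$ for all $\eps\in(0,1)$. Choosing $\eps$ suitably, we arrive at $\mathbf X(r)^2\le\frac12\mathbf X(R)^2+\CC\,\T^2$. Lemma~\ref{lem:iter} yields
\begin{equation}\label{est:H1s}
\|u\|_{H^{1+s}(B_{7/4})}\le C\,\T,
\end{equation}
and the theorem follows by scaling.
\end{proof}

\section{The case \texorpdfstring{$N<4+2s$}{N<4+2s}}\label{sec:low}

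Combining \eqref{en:G} and \eqref{est:H1s} we have
\begin{equation}\label{est:G}
\mathbf G_h(\tfrac32)\le C\,\T^2\qquad\mbox{for }0<|h|\le\tfrac1{16}.
\end{equation}
On a small ball, one of the functions $w_h^+$ and $w_h^-$ must therefore have a small integral. This gives a one-sided bound for a second derivative of the mollified solution, and either sign is enough to control its gradient.

\begin{proof}[\textbf{\upshape Proof of Theorem~\ref{thm:low}}]
In this proof the constants may also depend on $\alpha$. Let $1\le r<R\le\frac32$ and $M(R):=[u]_{C^{0,\alpha}(B_R)}<\infty$. Let $0<\eps\le\rho\le\frac13(R-r)$, and put $U:=u*\phi_\eps$ with a standard mollifier $\phi_\eps\ge0$ supported in $B_\eps$.

Fix $x\in B_r$ and a unit vector $e$. For $h=te$ with small $t>0$, estimate \eqref{est:G} gives
$$
\int_{B_{3\rho}(x)}w_h^+\dy\int_{B_{3\rho}(x)}w_h^-\dy\le C\rho^{N+2s}\T^2.
$$
Along some sequence $t\to0$, one and the same factor is at most $C\rho^{\frac N2+s}\T$. Moreover, $w_h*\phi_\eps\to-\partial_{ee}U$. With $A:=C\eps^{-N}\rho^{\frac N2+s}\T$ it follows that
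$$
\mbox{either}\quad\partial_{ee}U\ge-A\ \mbox{ in }B_\rho(x),\qquad\mbox{or}\quad\partial_{ee}U\le A\ \mbox{ in }B_\rho(x).
$$
In both cases Taylor's formula gives
$$
\rho|\partial_eU(x)|\le\max_\pm|U(x\pm\rho e)-U(x)|+\tfrac12A\rho^2.
$$
Since $x$ and $e$ were arbitrary,
\begin{equation}\label{est:gradU}
\|\nabla U\|_{L^\infty(B_r)}\le M(R)\rho^{\alpha-1}+C\eps^{-N}\rho^{\frac N2+s+1}\T.
\end{equation}
We also have $|u-U|\le M(R)\eps^\alpha$ and $|U|\le C\eps^{-N}\T$ in $B_r$.

Fix $\theta\in(0,1)$ with $2\theta^\alpha+\theta^{1-\alpha}\le\frac12$, and set $d_o:=\frac\theta3(R-r)$. Let $x,y\in B_r$ and $d:=|x-y|>0$. If $d\le d_o$, we choose $\eps=\theta d$ and $\rho=d/\theta$. Then \eqref{est:gradU} implies
$$
|u(x)-u(y)|\le(2\theta^\alpha+\theta^{1-\alpha})M(R)d^\alpha+Cd^{2+s-\frac N2}\T\le\big(\tfrac12M(R)+C\,\T\big)d^\alpha .
$$
If $d>d_o$, we choose $\eps=\theta d_o$ and use the bound for $|U|$ to get
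$$
|u(x)-u(y)|\le2\theta^\alpha M(R)d^\alpha+C\eps^{-N}\T\le\big(\tfrac12M(R)+\CC\,\T\big)d^\alpha .
$$
Thus $M(r)\le\frac12M(R)+\CC\,\T$, and Lemma~\ref{lem:iter} gives $M(1)\le C\,\T$. Together with $\|u\|_{L^1(B_1)}\le C\,\T$ this proves \eqref{est:Holder}.
\end{proof}

\section{The case \texorpdfstring{$5\le N\le2+8s$}{5<=N<=2+8s}}\label{sec:high}

Throughout this section $5\le N\le2+8s$. Hence $s\ge\frac38$ and
$$
\gamma:=\tfrac{N-2s}2\le1+3s .
$$
In \S\,\ref{sec:weighted} we prove a weighted inequality that is valid for arbitrary functions. In \S\,\ref{sec:high-holder} we show that stable solutions nearly satisfy the opposite inequality, and we deduce Theorem~\ref{thm:high}.

\subsection{A weighted inequality}\label{sec:weighted}
Let $\dot H^s$ be the completion of $C_c^\infty(\R^N\setminus\{0\})$ in the norm $\|\psi\|_s:=\E(\psi)^{1/2}$. The dual norm, defined for distributions on $\R^N\setminus\{0\}$, is denoted by $\|\cdot\|_{-s}$. Hardy's inequality (see \cite{Yafaev}) and its dual form read
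\begin{equation}\label{Hardy}
\int\psi^2|x|^{-2s}\dx\le C\|\psi\|_s^2,\qquad\|g\|_{-s}^2\le C\int g^2|x|^{2s}\dx .
\end{equation}
For $0<\alpha<\frac14$ we define
$$
\A\phi:=|x|^{-\gamma-\alpha}\,x\cdot\nabla\phi,\qquad\B\phi:=\A(L\phi).
$$

Let $\phi\in H^{1+s}$ be supported in $B_1$. Then $\|\nabla L\phi\|_{-s}\le C\|\phi\|_{H^{1+s}}$, and $|\nabla L\phi|\le C\|\phi\|_{L^1}|x|^{-N-2s-1}$ outside $B_2$. By \eqref{Hardy} it follows that
\begin{equation}\label{B-outer}
\|\omega\,\B\phi\|_{-s}\le C(\omega)\|\phi\|_{H^{1+s}}
\end{equation}
for every smooth $\omega$ that vanishes near the origin and equals $1$ outside $B_1$. If in addition $\phi=0$ in $B_\rho$, then $|\nabla L\phi|\le C(\rho)\|\phi\|_{L^1}$ in $B_{\rho/2}$. Using \eqref{Hardy} again, we get
\begin{equation}\label{AB-bounded}
\|\A\phi\|_s+\|\B\phi\|_{-s}\le C(\rho)\|\phi\|_{H^{1+s}}.
\end{equation}

\begin{proposition}[Weighted inequality]\label{prop:Mellin}
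There are $\alpha\in(0,\frac14)$ and $c>0$, depending only on $N$ and $s$, such that
\begin{equation}\label{est:Mellin}
\|\B\phi\|^2_{-s}\ge\|\A\phi\|_s^2+c\int\frac{\phi^2}{|x|^{N+2\alpha}}\dx
\end{equation}
for all $\phi\in H^{1+s}$ with compact support in $B_1\setminus\{0\}$.
\end{proposition}

\begin{proof}
By \eqref{AB-bounded} we may assume that $\phi$ is smooth.

{\bf Step 1: Diagonalization.} For a spherical harmonic $Y$ of degree $\ell$ and $-N<\re z<2s$ we have
$$
L\big(|x|^zY(\tfrac x{|x|})\big)=\Lambda_\ell(z)|x|^{z-2s}Y(\tfrac x{|x|}),\qquad\Lambda_\ell(z):=4^sP\big(\tfrac{\ell-z}2\big)P\big(\tfrac{\ell+z}2+\gamma\big),
$$
in $\R^N\setminus\{0\}$. This classical formula follows from \cite[Chapter IV, Theorem 4.1]{SW} by analytic continuation; see also \cite{Yafaev}. By Stirling's formula,
$$
\Lambda^*_\ell(\xi):=\Lambda_\ell(-\gamma+i\xi)=4^s\big|P\big(\tfrac{\ell+\gamma+i\xi}2\big)\big|^2\ge c>0 .
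$$
Write $x=e^t\theta$ with $|\theta|=1$. Let $\mathcal F$ be the unitary map given by the Fourier transform in $t$ and the expansion in an orthonormal basis of spherical harmonics. The sums below run over this basis. Plancherel's theorem and duality give
$$
\|\psi\|_s^2=\sum\int\Lambda^*_\ell\,|\mathcal F(e^{\gamma t}\psi)|^2\dxi,\qquad\|g\|_{-s}^2=\sum\int\frac{|\mathcal F(e^{(\gamma+2s)t}g)|^2}{\Lambda^*_\ell}\dxi .
$$
Let $\Phi:=\mathcal F(e^{-\alpha t}\phi)$ and $z:=\alpha+i\xi$. Then
$$
\mathcal F(e^{\gamma t}\A\phi)=z\Phi,\qquad\mathcal F(e^{(\gamma+2s)t}\B\phi)=(z-2s)\Lambda_\ell(z)\Phi,
$$
and the integral in \eqref{est:Mellin} equals $\sum\int|\Phi|^2\dxi$. Hence
$$
\|\B\phi\|^2_{-s}-\|\A\phi\|_s^2=\sum\int|z|^2\Lambda_\ell^*\,(\mathbf M_\ell-1)|\Phi|^2\dxi,\qquad\mathbf M_\ell:=\frac{|z-2s|^2|\Lambda_\ell(z)|^2}{|z|^2\Lambda_\ell^*(\xi)^2}.
$$
Since $|z|^2\ge\alpha^2(1+\xi^2)$, it suffices to show that for small $\alpha>0$
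\begin{equation}\label{est:M}
\mathbf M_\ell\ge1+\frac c{1+\xi^2}\qquad\mbox{for all }\ell\ge0,\ \xi\in\R .
\end{equation}
We use Lemma~\ref{lem:Gamma}, which applies with $b=\frac\gamma2$, together with the bound
\begin{equation}\label{logP}
|(\log P)''(w)|\le2s\sum_{j\ge0}|w+j|^{-3}\le\frac C{1+|w|^2}\qquad\mbox{for }\re w\ge\tfrac14 .
\end{equation}

{\bf Step 2: The case $\ell=0$.} Since $\frac{z-2s}zP(-\frac z2)=P(1-\frac z2)$, we have
$$
\mathbf M_0=\frac{|P(1-\frac z2)P(\gamma+\frac z2)|^2}{|P(\frac{\gamma+i\xi}2)|^4}.
$$
This expression is smooth up to $\alpha=0$, and \eqref{logP} gives $|\partial_\alpha\log\mathbf M_0|\le C/(1+\xi^2)$. At $\alpha=0$, Lemma~\ref{lem:Gamma} yields
$$
\mathbf M_0=\frac{1+4s^2/\xi^2}{\Pi(\frac\gamma2,\frac\gamma2,\frac\xi2)}\ge\frac{\xi^2+4s^2}{\xi^2+4\vartheta s^2}
$$
for $\xi\ne0$, and the lower bound persists at $\xi=0$ by continuity. Thus \eqref{est:M} holds for $\ell=0$ and small $\alpha$.

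{\bf Step 3: The case $\ell\ge1$.} Here
$$
\mathbf M_\ell=\frac1{\Pi_\alpha}\Big(1+\frac{4s(s-\alpha)}{\xi^2+\alpha^2}\Big),\qquad\Pi_\alpha:=\Pi\big(\tfrac{\ell+\gamma}2,\tfrac{\gamma+\alpha}2,\tfrac\xi2\big).
$$
All arguments of $P$ in $\Pi_\alpha$ have real part at least $\frac14$. So \eqref{logP} gives $\Pi_0\le C$ and $\Pi_\alpha\le\Pi_0+C\alpha/(1+\xi^2)$, uniformly in $\ell$. By Lemma~\ref{lem:Gamma} we also have $\Pi_0\le1+4\vartheta s^2/\xi^2$. Fix $\vartheta'\in(\vartheta,1)$. For a sufficiently small $\delta=\delta(N,s)\in(0,1)$, the two bounds on $\Pi_0$ imply $\Pi_0\le1+4\vartheta's^2/(\xi^2+\delta^2)$. For $\alpha\le\delta$ we conclude that
$$
\mathbf M_\ell\ge\frac{\xi^2+\delta^2+4s(s-\alpha)}{\xi^2+\delta^2+4\vartheta's^2+C\alpha}.
$$
This gives \eqref{est:M} when $\alpha$ is small.
\end{proof}

\subsection{H\"older regularity}\label{sec:high-holder}
Stability is available only inside $\Omega$, so we need cut-off functions that hardly increase the energy.

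\begin{lemma}\label{lem:logcut}
For every $\delta\in(0,1)$ there is $\chi\in C_c^\infty(B_{1/4},[0,1])$, equal to $1$ near the origin, such that $\|\chi\psi\|_s^2\le(1+\delta)\|\psi\|_s^2$ for all $\psi\in\dot H^s$.
\end{lemma}

\begin{proof}
Let $\sigma\colon\R\to[0,\frac\pi2]$ be smooth, with $\sigma=0$ near $-\infty$, $\sigma=\frac\pi2$ on $[-2,\infty)$, and $|\sigma'|\le\eps$. Put $\chi:=\cos\sigma(\log|x|)$ and $\tilde\chi:=\sin\sigma(\log|x|)$. Adding the identities \eqref{localization} for $\chi$ and $\tilde\chi$, we get
$$
\E(\chi\psi)+\E(\tilde\chi\psi)\le\E(\psi)+\eps^2\int\psi^2(x)\int\log^2\tfrac{|y|}{|x|}\,K(x-y)\dy\dx .
$$
The inner integral equals $C|x|^{-2s}$. The claim follows from \eqref{Hardy} if $\eps$ is small.
\end{proof}

\begin{proof}[\textbf{\upshape Proof of Theorem~\ref{thm:high}}]
Let $\alpha$ be as in Proposition~\ref{prop:Mellin}. In Steps 1 and 2 we assume that $u(0)=0$. We set
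$$
\zeta:=\zeta_{\frac14,\frac34},\qquad v:=\zeta u,\qquad\mathbf I:=\int\frac{v^2}{|x|^{N+2\alpha}}\dx .
$$
Since $u\in C^1(B_2)$, the integral $\mathbf I$ is finite.

{\bf Step 1: Dyadic decomposition.} We claim that
\begin{equation}\label{est:step1}
\|\A v\|_s^2\le C(\mathbf I+\T^2)\qquad\mbox{and}\qquad\|\B v\|_{-s}^2\ge\|\A v\|_s^2+c\,\mathbf I .
\end{equation}
Write $v=\sum_{j\ge0}v_j$, where $v_j(x):=(\zeta(2^jx)-\zeta(2^{j+1}x))u(x)$ is supported in the annulus $\{2^{-j-2}\le|x|\le2^{-j}\}$. The function $u(2^{-j}\cdot)$ is a stable solution with the nonlinearity $2^{-2sj}f$. So \eqref{est:H1s}, \eqref{AB-bounded} and scaling give
$$
\|\A v_j\|_s+\|\B v_j\|_{-s}\le Ct_j,\qquad t_j:=2^{j\alpha}\T(u;0,2^{-j}).
$$
For $k\ge1$ let $a_k$ be $2^{k\alpha}$ times the mean value of $|u|$ on $B_{2^{-k}}\setminus B_{2^{-k-1}}$. Splitting the integral that defines $t_j$ into annuli, we find
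$$
t_j\le C\sum_{k\ge1}2^{-(2s-\alpha)|j-k|}a_k+C2^{-(2s-\alpha)j}\T .
$$
We have $\sum a_k^2\le C\,\mathbf I$. Also $\sum a_k<\infty$, because $u(x)=O(|x|)$. Young's inequality for convolutions yields $\sum t_j^2\le C(\mathbf I+\T^2)$ and $\sum t_j<\infty$.

Consequently the series $\A v=\sum\A v_j$ and $\B v=\sum\B v_j$ converge absolutely in the respective norms. Applying \eqref{est:Mellin} to the partial sums gives the second inequality in \eqref{est:step1}. For $k\ge j+3$, the supports of $v_j$ and $v_k$ are at distance at least $2^{-j-3}$. Hence, by \eqref{Hardy},
$$
|\E(\A v_j,\A v_k)|\le C2^{j(N+2s)}\|\A v_j\|_{L^1}\|\A v_k\|_{L^1}\le C2^{-(k-j)(\frac N2+s)}t_jt_k .
$$
Therefore $\|\A v\|_s^2\le C\sum t_j^2$, which proves the first inequality in \eqref{est:step1}.

{\bf Step 2: Use of stability.} Let $\delta\in(0,1)$ and take $\chi$ from Lemma~\ref{lem:logcut}. By \eqref{eq:loc-u} we have $\B v=V\A v+\A F$ in $B_{1/4}\setminus\{0\}$. Thus
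$$
\B v=\chi^2V\A v+\chi^2\A F+(1-\chi^2)\B v .
$$
By \eqref{Hardy} and \eqref{eq:loc-u}, $\|\chi^2\A F\|_{-s}\le C\,\T$. By \eqref{B-outer} and \eqref{est:H1s}, $\|(1-\chi^2)\B v\|_{-s}\le C(\delta)\T$. For the first term we use $V\ge0$ and stability. For any $\psi\in C_c^\infty(\R^N\setminus\{0\})$,
\begin{align*}
\bigg|\int\chi^2V\A v\,\psi\dx\bigg|&\le\bigg[\int V(\chi\A v)^2\dx\bigg]^{\frac12}\bigg[\int V(\chi\psi)^2\dx\bigg]^{\frac12}\\
&\le\|\chi\A v\|_s\|\chi\psi\|_s\le(1+\delta)\|\A v\|_s\|\psi\|_s .
\end{align*}
Hence $\|\B v\|_{-s}^2\le(1+4\delta)\|\A v\|_s^2+C(\delta)\T^2$. Comparing with \eqref{est:step1}, we get
$$
c\,\mathbf I\le4\delta\|\A v\|_s^2+C(\delta)\T^2\le C\delta\,\mathbf I+C(\delta)\T^2.
$$
We fix $\delta=\delta(N,s)$ small and obtain $\mathbf I\le C\,\T^2$.

{\bf Step 3: Conclusion.} For general $u$ we apply this bound to $u-u(0)$. It follows that
$$
\rho^{-N}\int_{B_\rho}|u-u(0)|\dx\le C\rho^\alpha\big(\T+|u(0)|\big)\qquad\mbox{for }0<\rho\le\tfrac12 .
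$$
In particular $|u(0)|\le C\rho^\alpha|u(0)|+C\rho^{-N}\T$, and a small $\rho$ gives $|u(0)|\le C\,\T$. We apply these estimates to $x\mapsto u(x_1+\frac x2)$ for each $x_1\in B_1$ and obtain
$$
|u(x_1)|+\rho^{-N-\alpha}\int_{B_\rho(x_1)}|u-u(x_1)|\dx\le C\,\T\qquad\mbox{for }0<\rho\le\tfrac14 .
$$
Campanato's characterization of H\"older spaces now yields \eqref{est:Holder}.
\end{proof}

\section{The extremal solution}\label{sec:extremal}

The interior estimates show that $u^*$ can become unbounded only near $\partial\Omega$. We exclude this by a blow-up argument. It requires a monotonicity property in the half-space $H:=\{x_N>0\}$, which we prove first.

\subsection{Monotonicity in the half-space}
The next lemma is a variant of results of Fall \& Weth \cite{FW} and of Barrios \& Del Pezzo \& Garc\'ia-Meli\'an \& Quaas \cite{BDGQ}. Our nonlinearity may vanish on an interval and need not be $C^1$. We therefore include a proof, using the direct method of moving planes of Chen \& Li \& Li \cite{CLL}.

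\begin{lemma}\label{lem:mono}
Let $g\colon[0,1]\to[0,\infty)$ be convex and Lipschitz, with $g(0)=g'(0^+)=0$. Suppose that $0\le v\le\min\{1,C_o(x_N^+)^s\}$ in $\R^N$ for some $C_o$, and that $Lv=g(v)$ in $H$. Then $v$ is nondecreasing in $x_N$.
\end{lemma}

\begin{proof}
By the Schauder estimates and the upper bound, $v$ is uniformly continuous on $\R^N$. Let $\mathcal V$ be the closure, under locally uniform convergence, of the translates of $v$ parallel to $\partial H$. This is a compact family of solutions of the same problem.

For $t\ge0$ let $x^t:=(x',2t-x_N)$ and $D(t):=\sup_{x_N\le t}(v(x)-v(x^t))$. Then $D$ is continuous and nonnegative, and $D(0)=0$. We must show that $D\equiv0$. If not, there are $t_j\to t_o\in[0,\infty)$ with $0<D_j:=D(t_j)\to0$. By compactness there are $v_j\in\mathcal V$ and points $x_j=a_je_N$, $0<a_j<t_j$, such that
$$
W_j(x):=v_j(x)-v_j(x^{t_j})
$$
satisfies $W_j\le D_j=W_j(x_j)$ in $\{x_N\le t_j\}$.

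For $y_N<t_j$ set $K_j(y):=K(x_j-y)-K(x_j-y^{t_j})>0$. The antisymmetry of $W_j$ gives
\begin{align*}
LW_j(x_j)&=\int_{\{y_N<t_j\}}(D_j-W_j)K_j\dy+2D_j\int_{\{y_N>t_j\}}K(x_j-y)\dy\\
&\ge\int_{\{y_N<0\}}v_j(y^{t_j})K_j(y)\dy+\frac{cD_j}{(t_j-a_j)^{2s}}.
\end{align*}
By convexity, $LW_j(x_j)\le g'_-(v_j(x_j))D_j$, where $g'_-$ is the left derivative. Since $g'_-$ is bounded, $t_j-a_j$ stays away from zero. Since $t_j$ is bounded and $g'(0^+)=0$, also $v_j(x_j)$ stays away from zero. Finally, the integral in the last line tends to zero.

Along a subsequence, $a_j\to a_o<t_o$ and $v_j\to v_o\in\mathcal V$ with $v_o\not\equiv0$. By Fatou's lemma, $v_o=0$ in $\{x_N>2t_o\}$. At any point of this set we get $0=g(0)=Lv_o<0$, a contradiction.
\end{proof}

\subsection{Boundedness of the extremal solution}
We can now complete the proof of the main theorem.

\begin{proof}[\textbf{\upshape Proof of Theorem~\ref{thm:extremal}}]
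The functions $u_\lambda$ are nonnegative, and they are continuous on $\R^N$ by \cite[Proposition 1.1]{RS-Dirichlet}. By Theorem~\ref{thm:low} or Theorem~\ref{thm:high} they satisfy \eqref{est:Holder}. Suppose that $M(\lambda):=\max u_\lambda\to\infty$ as $\lambda\uparrow\lambda^*$.

{\bf Step 1: Choice of the heights.} Let $0<\lambda_0<\lambda_1<\lambda^*$, $\theta\in(0,1)$ and $\lambda_\theta:=(1-\theta)\lambda_0+\theta\lambda_1$. Since $f(u_{\lambda_0})\le f(u_{\lambda_1})$ and $f$ is convex, the function $z:=(1-\theta)u_{\lambda_0}+\theta u_{\lambda_1}$ satisfies
$$
Lz\ge\lambda_\theta\big[(1-\theta)f(u_{\lambda_0})+\theta f(u_{\lambda_1})\big]\ge\lambda_\theta f(z)\quad\mbox{in }\Omega.
$$
The minimal solution is obtained by monotone iteration starting from $0$, and so $u_{\lambda_\theta}\le z$. Thus $M$ is convex, hence continuous, and it takes all large values. Put
$$
\sigma:=\limsup_{t\to\infty}\frac{f(t)}{tf'(t)}\in[0,1].
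$$
We can choose $\lambda_k\uparrow\lambda^*$ such that $M_k:=M(\lambda_k)$ satisfies $f(M_k)/(M_kf'(M_k))\to\sigma$.

{\bf Step 2: Blow-up.} Let $x_k$ be a maximum point of $u_{\lambda_k}$. Let $z_k$ be a nearest point of $\partial\Omega$, and put $d_k:=|x_k-z_k|$. By \eqref{est:Holder} we have $M_k\le Cd_k^{-N}\|u^*\|_{L^1}$, so that $d_k\to0$. Choose orthogonal maps $O_k$ with $x_k=z_k+d_kO_ke_N$, and define
$$
v_k(x):=\frac{u_{\lambda_k}(z_k+d_kO_kx)}{M_k},\qquad g_k(t):=\frac{\lambda_kd_k^{2s}}{M_k}f(M_kt).
$$
Then $0\le v_k\le1=v_k(e_N)$. Each $v_k$ is a stable solution of $Lv_k=g_k(v_k)$ in a domain $\Omega_k$ and vanishes outside it, and the domains $\Omega_k$ converge to $H$.

The constants in \eqref{est:Holder} do not depend on $g_k$. Hence, along a subsequence, $v_k\to v$ locally uniformly in $H$ and almost everywhere in $\R^N$. Here $0\le v\le1=v(e_N)$, and $v=0$ outside $H$. Let $B:=B_{1/2}(e_N)$. Testing the equation and the stability inequality with a fixed cut-off function, we obtain
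\begin{equation}\label{est:mass}
\int_B\big[g_k(v_k)+g_k'(v_k)\big]\dx\le C .
\end{equation}

{\bf Step 3: The case $\sigma=0$.} For every $\eps>0$ there is $C_\eps$ such that $f(t)\le\eps tf'(t)+C_\eps$ for all $t\ge0$. Thus
$$
g_k(v_k)\le\eps g_k'(v_k)+C_\eps\lambda_kd_k^{2s}/M_k .
$$
By \eqref{est:mass}, $g_k(v_k)\to0$ in $L^1(B)$. So $v$ is $s$-harmonic in $B$, and in particular smooth there. This contradicts $Lv(e_N)=\int(1-v(y))K(e_N-y)\dy>0$.

{\bf Step 4: The case $\sigma>0$.} In this step the constants may depend on $\sigma$. For large $k$ we have $g_k'(1)\le\frac2\sigma g_k(1)$. By convexity, $g_k\ge\frac12g_k(1)$ on $[1-\frac\sigma4,1]$. By \eqref{est:Holder}, $v_k\ge1-\frac\sigma4$ in a fixed ball around $e_N$. Hence \eqref{est:mass} bounds $g_k(1)$, and therefore also $g_k'(1)$. Moreover, $g_k(0)\to0$. Along a subsequence, $g_k$ converges uniformly on $[0,1]$ to a convex Lipschitz function $g\ge0$ with $g(0)=0$, and $Lv=g(v)$ in $H$.

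We check the remaining hypotheses of Lemma~\ref{lem:mono}. By \cite[Lemma 2.6]{RS-Dirichlet} there is a continuous function $\varphi\in H^s_{\rm loc}(\R^N)$ with
$$
0\le\varphi\le C\min\{1,\dist(\cdot,B_1)^s\},\qquad\varphi\ge1\mbox{ outside }B_4,\qquad L\varphi\ge1\mbox{ in }B_4\setminus\overline{B_1}.
$$
For large $k$, the domain $\Omega_k$ has an exterior unit ball at each boundary point, and $Lv_k\le C$ in $\Omega_k$. Comparison with multiples of translates of $\varphi$ gives $v_k\le C\dist(\cdot,\R^N\setminus\Omega_k)^s$. Therefore $v\le C(x_N^+)^s$.

Next, $v>0$ in $H$, since at a zero we would have $0=g(0)=Lv<0$. By convexity,
$$
\liminf_{k\to\infty}g_k'(v_k)\ge\frac{g(v)}v\ge g'(0^+)\quad\mbox{in }H.
$$
Stability and Fatou's lemma give $g'(0^+)\int\psi^2\dx\le\E(\psi)$ for all $\psi\in C_c^\infty(H)$. Dilating $\psi$, we find $g'(0^+)=0$.

By Lemma~\ref{lem:mono}, $v$ is nondecreasing in $x_N$. In particular $v(2e_N)=v(e_N)=1$, and hence
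$$
0=Lv(e_N)-Lv(2e_N)=\int\big(v(2e_N+y)-v(e_N+y)\big)K(y)\dy .
$$
The integrand is nonnegative, and it is positive where $-2<y_N<-1$. This is a contradiction.

Thus $M(\lambda)$ stays bounded as $\lambda\uparrow\lambda^*$, and $u^*\in L^\infty(\Omega)$.
\end{proof}

\end{document}
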